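\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}\newcommand{\bE}{\mathbf E}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cQ}{\mathcal Q}\newcommand{\cY}{\mathcal Y}
\newcommand{\fh}{\mathfrak h}\newcommand{\fg}{\mathfrak g}\newcommand{\ff}{\mathfrak f}
\newcommand{\sS}{\mathsf S}\newcommand{\sE}{\mathsf E}
\newcommand{\sa}{\mathsf a}\newcommand{\sfb}{\mathsf b}\newcommand{\sfc}{\mathsf c}
\newcommand{\T}{\mathrm T}\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
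\newcommand{\osc}{\operatorname{osc}}\newcommand{\Li}{\operatorname{Li}}

\title[Spectrum of exclusion processes on a ring]{The spectral gap and Lyapunov exponents of asymmetric exclusion processes on a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the exclusion process on a ring of $n$ sites with a finite-range jump kernel of nonzero mean. We prove that the top of the spectrum of its generator, magnified by $n^{3/2}$, converges to an explicit set that depends on neither the kernel nor the density. In particular, the spectral gap has the asymptotics predicted by Gwa and Spohn, including the constant. We also prove that the Lyapunov exponents of the total current converge to the Derrida--Lebowitz function. As a corollary, the large deviation rate function of the current has a universal scaling limit.
\end{abstract}
\maketitle

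\section{Introduction}
\subsection{The model and main results}
Fix a \emph{kernel} $p:\Z\setminus\{0\}\to[0,\infty)$ whose support is finite and generates $\Z$, and assume that $\gamma:=\sum_r rp(r)>0$. Place $m$ particles on $\Z/n\Z$, at most one per site. A particle at $x$ jumps to $x+r$ at rate $p(r)$, provided that site is empty. We write $L_p$ for the generator of this Markov chain. The uniform measure is invariant. The process is the ASEP when $p$ is supported on $\{\pm1\}$, and the TASEP when $p=\mathbf 1_{\{1\}}$. For other kernels no exact solution is known. We let $n\to\infty$ with $\rho:=m/n$ in a compact subset of $(0,1)$, and set $\chi:=\rho(1-\rho)$.

Let $Y_t$ be the total signed displacement of the particles up to time $t$. Its \emph{Lyapunov exponents} are
\[
\lambda_n(\vartheta):=\lim_{t\to\infty}\frac1t\log\Ex[e^{\vartheta Y_t}],\qquad\vartheta\in\R .
\]
Das and Zhu \cite{DZ} computed Lyapunov exponents of the current for ASEP on $\Z$ with step initial data. They found that the resulting rate function is that of TASEP once time is multiplied by $\gamma$. On a ring, Lyapunov exponents are eigenvalues, and a much wider coincidence has been expected since the 1990s: at the Kardar--Parisi--Zhang (KPZ) scale $n^{-3/2}$, the eigenvalues should depend on $p$ only through $\gamma$. We prove this.

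For $0<\im\mu<2\pi$ and $j\in\Z$ define
\begin{gather*}
\sS(\mu):=\frac1{2\pi}\int_\R\log(1-e^{\mu-y^2/2})\,dy=-\frac{\Li_{3/2}(e^\mu)}{\sqrt{2\pi}},\\
\sE(\mu):=\frac1{2\pi}\int_\R y^2\log(1-e^{\mu-y^2/2})\,dy=-\frac{\Li_{5/2}(e^\mu)}{\sqrt{2\pi}},
\end{gather*}
and $\zeta_j(\mu):=\sqrt{-2(\mu+2\pi ij)}$ with positive real part. Extend these functions continuously to the closed strip. For finite sets $P,H\subset\Z$ of equal size put
\[
\sS_{P,H}:=\sS-\sum_{j\in P}\zeta_j-\sum_{j\in H}\zeta_j,\qquad
\sE_{P,H}:=\sE+\frac13\sum_{j\in P}\zeta_j^3+\frac13\sum_{j\in H}\zeta_j^3 .
\]
The limiting spectrum is the set
\[
\Sigma:=\Big\{\Big(\sum_{j\in P}j-\sum_{j\in H}j,\ \sE_{P,H}(\mu)\Big):\ |P|=|H|,\ 0\le\im\mu\le2\pi,\ \sS_{P,H}(\mu)=0\Big\}\subset\Z\times\mathbb C .
\]
A function of the configuration has \emph{momentum} $k\in(-\frac n2,\frac n2]$ if moving all particles one step to the right multiplies it by $e^{2\pi ik/n}$. Let $\Sigma_n$ be the set of pairs $(k,e)$ such that
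\[
\gamma(1-2\rho)\frac{2\pi ik}{n}+\frac{\gamma\sqrt\chi}{n^{3/2}}\,e
\]
is a nonzero eigenvalue of $L_p$ on functions of momentum $k$.

\begin{theorem}\label{t:spec}
Every point of $\Sigma$ is the limit of a sequence $(k_n,e_n)\in\Sigma_n$. Conversely, if $(k_n,e_n)\in\Sigma_n$ for infinitely many $n$ and $\re e_n$ is bounded below, then a subsequence converges to a point of $\Sigma$.
\end{theorem}

The \emph{spectral gap} is the minimum of $-\re E$ over the nonzero eigenvalues $E$ of $L_p$.

\begin{theorem}\label{t:gap}
Let $\nu_*=3.5156\ldots$ be the unique real solution of $\sS(\nu+i\pi)=2\re\zeta_0(\nu+i\pi)$. Then
\[
\lim_{n\to\infty}\frac{n^{3/2}}{\gamma\sqrt\chi}\operatorname{gap}(L_p)=g_*:=-\sE(\nu_*+i\pi)-\tfrac23\re\big[\zeta_0(\nu_*+i\pi)^3\big]=13.018\ldots
\]
\end{theorem}

The Derrida--Lebowitz function $\Lambda:\R\to\R$ is the function whose graph consists of the origin, the points $(\sS(\mu),\sE(\mu))$ with $e^\mu\in(-\infty,1]$, and the points $(\sS_{\{0\},\{0\}}(\mu),\sE_{\{0\},\{0\}}(\mu))$ with $\mu\le0$. It satisfies $\Lambda(s)\asymp s^{5/3}$ as $s\to\infty$ and $\Lambda(s)\sim|s|^3/12$ as $s\to-\infty$.

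\begin{theorem}\label{t:lyap}
Assume in addition that $1$ or $-1$ is a sum of elements of the support of $p$. Then, locally uniformly in $s\in\R$,
\begin{equation}\label{e:lyap}
\lambda_n(\vartheta)=\gamma\chi n\vartheta+\frac{\gamma\sqrt\chi}{n^{3/2}}\big(\Lambda(s)+o(1)\big),\qquad\vartheta=\frac{s}{\sqrt\chi\,n^{3/2}} .
\end{equation}
Consequently the rate function $I_n$ in the large deviation principle for $Y_t/t$ as $t\to\infty$ satisfies
\[
\lim_{n\to\infty}\frac{n^{3/2}}{\gamma\sqrt\chi}\,I_n\big(\gamma\chi(n+y)\big)=\Lambda^*(y):=\sup_{s\in\R}\,\{sy-\Lambda(s)\},\qquad y\in\R .
\]
\end{theorem}

\begin{remark}
The extra assumption is the usual irreducibility condition for couplings of exclusion processes. It excludes only totally asymmetric kernels with $p(1)=0$.
\end{remark}

\begin{remark}
We have $\Lambda^*(y)\sim\frac43|y|^{3/2}$ as $y\to-\infty$. At $\rho=\frac12$ and $\gamma=1$, lowering the current by the fraction $\e=|y|/n$ thus costs about $\frac23\e^{3/2}$ per unit time. This is the behavior near zero of the upper-tail rate function in \cite{DZ}.
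\end{remark}

\subsection{Sketch of proof}
We first compare $L_p$ with TASEP at times of order $n^{3/2}$. Rapidly decreasing kernels preserve the order of height functions. For them, adding enough symmetric jumps can only increase the diffusion constant of $Y_t$. This traps the diffusion constant between those of TASEP and of an ASEP with strong symmetric part, which agree to leading order. The difference of two diffusion constants is a sum of nonnegative terms, and we show that these terms control all macroscopic correlations. Finally, correlations are bounded holomorphic functions of the jump rates, so the conclusion extends from rapidly decreasing kernels to all kernels.

Agreement of macroscopic correlations does not by itself locate eigenvalues. The generators are not normal, and slow modes could be invisible on the macroscopic scale. We therefore show that the TASEP semigroup at time $\tau n^{3/2}$ is uniformly close, in operator norm, to a finite-rank operator built from macroscopic observables. The main estimate is a bound on Bethe eigenfunctions, uniform over all configurations, which comes from a maximum principle. This compactness passes to $L_p$ and turns the comparison into convergence of resolvents in norm. The TASEP eigenvalues are then read off from the Bethe equations.

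\subsection{Comparison to previous works}
Gwa and Spohn \cite{GS} obtained the constant in Theorem \ref{t:gap} for TASEP at half filling by the Bethe ansatz. Kim \cite{Kim} treated ASEP, and Golinelli and Mallick \cite{GM} gave a simpler derivation for TASEP. The description of the set $\Sigma$ is due to Prolhac \cite{Pr}, for TASEP. Derrida and Lebowitz \cite{DL} found \eqref{e:lyap} for TASEP, Lee and Kim \cite{LK} extended it to ASEP, and Derrida and Appert \cite{DA} argued that it is universal. None of the limiting formulas above is therefore new. Those derivations are physics arguments specific to nearest-neighbor jumps. We know of no earlier proof of Theorems \ref{t:spec}--\ref{t:lyap} for ASEP, or for any other kernel different from TASEP.

In the mathematical literature, Baik and Liu \cite{BL} and Baik, Liao and Liu \cite{BLL} found the limiting distributions of periodic TASEP at times of order $n^{3/2}$. Aggarwal, Corwin and Schmid \cite{ACS} proved that periodic ASEP converges to the periodic KPZ fixed point. Schmid and Sly \cite{SS} showed that periodic TASEP mixes in time of order $n^{3/2}$, which bounds its gap from below.

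Comparing exclusion processes through the sector inequality of Xu and Varadhan \cite{Va} goes back to Sethuraman \cite{Se} and Quastel and Valk\'o \cite{QV}, who obtained bounds up to constants. Quastel and Sarkar \cite{QS} used it for limit theorems; see \cite{DaZh} for a statement in a regime of small perturbations of TASEP. Our monotonicity step resembles Slepian's inequality and the enhancement argument of \cite{AG}. We also use the skew time reversibility of TASEP \cite{MQR} and the stationary comparison of Cator and Pimentel \cite{CP}. Lemma \ref{l:unif} is related to the hitting-time formulas of \cite{MQR,BLL}, and Lemma \ref{l:mono} is a version of estimates in \cite{BM,DaZh}.

\subsection*{Notation}
Positive constants $c,C$ may depend on $p$, the range of densities and other fixed parameters, but not on $n$. By a time change we take $\gamma=1$ for all kernels. The index $\T$ refers to TASEP, and $P^p_t:=e^{tL_p}$. We write $\bE$ for the uniform average over configurations, $\langle f,g\rangle:=\bE[\bar fg]$, and $\|\cdot\|$ for the associated norm. Processes are stationary unless stated otherwise. In asymptotic statements $t=\tau n^{3/2}$ with $\tau>0$ fixed. It suffices to argue along subsequences, so we assume that $\rho=m/n$ converges.

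\subsection*{Outline}
Section \ref{s:main} reduces the theorems to three propositions and a coupling lemma. Section \ref{s:comp} compares $L_p$ with TASEP, and Section \ref{s:tasep} analyzes TASEP. Appendix \ref{s:app} proves the coupling lemma.

\section{Proof of Main Results}\label{s:main}
\subsection{Properties of $\Sigma$ and of height profiles}

\begin{proposition}\label{p:sigma}
The maximum of $\re e$ over $(k,e)\in\Sigma$ equals $-g_*$.
\end{proposition}
\begin{proof}
Suppose $\sS_{P,H}(\mu)=0$ with $\mu=\nu+i\varphi$. By complex conjugation we may take $0\le\varphi\le\pi$. Write $\zeta_j=a_j-ib_j$ for $j\ge0$ and $\zeta_j=a_j+ib_j$ for $j<0$. Then $a_j=a(|\varphi+2\pi j|)$ and $b_j=b(|\varphi+2\pi j|)$, where
\[
a(x)^2=\sqrt{\nu^2+x^2}-\nu,\qquad b(x)^2=\sqrt{\nu^2+x^2}+\nu .
\]
Sums over $j$ below run over $P$ and $H$ with multiplicity. We have $\re\sS=\sum a_j\ge0$. This rules out $\varphi=0$, $\nu\le0$, where $\sS<0$. Hence $b_0>0$.

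We claim that $-b_0\le\im\sS\le0$. The upper bound is clear from the integral, and it is strict unless $\varphi=\pi$. The harmonic function $\im\sS+b_0$ vanishes on $\varphi=0$, is positive on $\varphi=\pi$, and is $O(1+|\nu|^{1/2})$. The lower bound follows by the Phragm\'en--Lindel\"of principle.

Since $\sS>0$ on $\varphi=\pi$, the sets $P,H$ are nonempty. Suppose they are singletons. The equation $\im\sS_{P,H}=0$ and the claim force one index to be nonnegative and the other negative. If the nonnegative index is $0$, they further force the other to be $-1$, and $\varphi=\pi$. The equation then reads $\sS(\nu+i\pi)=2a(\pi)$. As $\nu$ increases, its left side increases from $0$ to $\infty$ and its right side decreases. So it has a unique root $\nu_*$, which gives $e=-g_*$.

In every other case, including $|P|\ge2$,
\[
\sum a_j\ge\min\{a(\pi)+a(2\pi),\ 2a(3\pi/2),\ 2a(\pi/2)+2a(\pi)\}.
\]
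For $\nu\le4$ this exceeds $2.8$, while $\re\sS(\mu)\le\sS(4+i\pi)<2.7$. Hence $\nu>4$. As $\frac13\re\zeta_j^3=-\frac23a_j^3-2\nu a_j$, we get
\[
\re\sE_{P,H}\le\re(\sE-2\nu\sS)=\frac1{2\pi}\int(y^2-2\nu)\log|1-e^{\mu-y^2/2}|\,dy .
\]
Put $x=y^2/2-\nu$. Replacing the logarithm by $(-x)_+$ gives $-\frac4{15\pi}(2\nu)^{5/2}<-15.3$. The error is at most
\[
\frac2\pi\int_{-\nu}^\infty\frac{|x\log(1-e^{-|x|})|}{\sqrt{2(\nu+x)}}\,dx\le\frac2\pi\Big(\frac{1.21}{\sqrt{2\nu}}+\frac{1.21}{\sqrt\nu}+\frac{\nu^{3/2}}2|\log(1-e^{-\nu/2})|\Big)<1.1,
\]
where we split the integral at $0$ and $-\nu/2$ and used $\sum k^{-3}<1.21$. Thus $\re e<-14<-g_*$.
\end{proof}

A \emph{height function} for the configuration $\eta$, or \emph{lift} of $\eta$, is a function $h$ on $\Z/n\Z$ with $h(0)\in\Z$ and $h(x)-h(x-1)=\rho-\eta(x)$. A jump from $x$ to $x+r$ with $r>0$ adds $1$ to $h$ on $[x,x+r)$, and the reverse jump subtracts $1$. In this way $L_p$ acts on functions of $h$. Put $\cA(h):=\sum_xh(x)$. Then $Y_t=\cA(h_t)-\cA(h_0)$ has mean $Jt$, where $J:=m(n-m)/(n-1)$. Set
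\[
\fh(x):=n^{-1/2}\big(h(nx)-\cA(h)/n\big),\qquad\cY:=n^{-3/2}(Y_t-Jt),
\]
with linear interpolation. The profile $\fh$ depends only on $\eta$. It lies in the space $C_0$ of continuous functions of mean zero on $\R/\Z$. Under $\bE$ it converges to a Gaussian measure of full support, and $\bE e^{c\|\fh\|_\infty^2}\le2$. Define
\[
|f|_{\rm w}:=\sup\big\{|\langle F,f\rangle|:\ |F|\le1,\ |F(\eta)-F(\eta')|\le\|\fh-\fh'\|_\infty\big\}.
\]
If $\|f_n\|$ is bounded, then along subsequences the complex measures $\bE[f_n;\fh\in\cdot\,]$ converge weakly to a measure with an $L^2$ density relative to the Gaussian. We call it a \emph{limit} of $f_n$. It vanishes exactly when $|f_n|_{\rm w}\to0$ along the subsequence.

\begin{lemma}\label{l:inj}
Let $u$ be such a limit. If $\int\min(\ff-\fg)\,u(d\fg)$ is the same for all continuous $\ff$, then $u=0$.
\end{lemma}
\begin{proof}
Let $\ff$ increase to the function that equals $a_i$ at $x_i$, $i\le k$, and $+\infty$ elsewhere. Then $\int\min_i(a_i-\fg(x_i))\,u(d\fg)$ is constant in $(a_i)$. Its right derivative in $a_1$ is $u\{\fg(x_i)-\fg(x_1)<a_i-a_1\text{ for all }i\ge2\}$. These numbers determine $u$.
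\end{proof}

\subsection{Proof of Theorems \ref{t:spec}, \ref{t:gap} and \ref{t:lyap}}
We use the following four statements.

\begin{proposition}\label{p:comp}
For every kernel and every $s\in\R$, $\Ex e^{s\cY}$ is bounded in $n$. If $(\fh_0,\fh_t,\cY)$ converges in law along a subsequence both for $p$ and for TASEP, then the two limits coincide.
\end{proposition}

\begin{proposition}\label{p:smooth}
If $\|f_n\|$ is bounded and $|f_n|_{\rm w}\to0$, then $\|P_t^\T f_n\|\to0$.
\end{proposition}

\begin{proposition}\label{p:tasep}
Theorem \ref{t:spec} and \eqref{e:lyap} hold for TASEP.
\end{proposition}

\begin{lemma}\label{l:mono}
Let $p$ be as in Theorem \ref{t:lyap}. If $h_0\le h_0'$ and the two processes use the same Poisson clocks, then $\Ex\exp(c\max(h_t-h_t'))\le Cn$ for all $t\ge0$.
\end{lemma}

We also use the sector inequality, proved in Lemma \ref{l:form}. With $\cE_1$ the Dirichlet form of nearest-neighbor exchanges, any two kernels satisfy
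\begin{equation}\label{e:sector}
-\re\langle f,L_pf\rangle\ge c\,\cE_1(f),\qquad|\langle f,(L_p-L_{p'})g\rangle|\le C\sqrt{\cE_1(f)\cE_1(g)} .
\end{equation}

\begin{proof}[Proof of Theorems \ref{t:spec} and \ref{t:gap}]
Let $\omega_n$ be any real sequence, $\e_n:=n^{-3/2}$, and
\[
R_p:=\e_n(\e_n+i\omega_n-L_p)^{-1}=\int_0^\infty e^{-\tau-i\omega_n\tau/\e_n}P^p_{\tau/\e_n}\,d\tau .
\]

\textbf{Step 1.} Put $v=R_\T f$ and $d=R_pf-v$. Then $(\e_n+i\omega_n-L_p)d=(L_p-L_\T)v$. Pairing with $d$ and using \eqref{e:sector} gives $\e_n\|d\|^2\le C\cE_1(v)\le C\e_n\|v\|\|f\|$. By Proposition \ref{p:smooth} and dominated convergence, both $R=R_\T$ and $R=R_p$ have the following property:
\begin{itemize}
\item[$(*)$] for each $\e>0$ there is $\delta>0$ such that, for large $n$, $\|f\|\le2$ and $|f|_{\rm w}\le\delta$ imply $\|Rf\|\le\e$.
\end{itemize}
Reflection of the ring conjugates $L_p$ to $L_p^*$, so the adjoints satisfy $(*)$ too.

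\textbf{Step 2.} We show that $\|R_p-R_\T\|\to0$. Take unit vectors $f_n,g_n$ and pass to a subsequence along which they have limits. Approximate the limiting densities within $\delta/2$ in $L^2$ by bounded Lipschitz functions $F,G$ on $C_0$ of $L^2$ norm less than $1$. Applying $(*)$ to $f_n-F$ and $g_n-G$ gives
\[
\langle f_n,(R_p-R_\T)g_n\rangle=\langle F,(R_p-R_\T)G\rangle+O(\e).
\]
The first term on the right tends to $0$ by Proposition \ref{p:comp} and dominated convergence.

\textbf{Step 3.} By tightness of $\fh$ and the Arzel\`a--Ascoli theorem, $|f|_{\rm w}\le\delta\|f\|$ on a subspace whose codimension is bounded in terms of $\delta$. By $(*)$, the $j$th singular value of $R_\T$ tends to $0$ as $n\to\infty$ and then $j\to\infty$. The same is true after restricting to mean-zero functions of a given momentum $k_n$. In bases obtained by orthonormalizing the left and right singular vectors alternately, these restrictions form a norm-precompact family of compact operators on $\ell^2$. The spectrum is continuous at compact operators \cite{Ne}. By Step 2, the spectra of the restrictions of $R_p$ and $R_\T$, with $0$ adjoined, are at Hausdorff distance $o(1)$.

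Now let $E_n$ be a nonzero eigenvalue of one of $L_p,L_\T$ with $\re E_n\ge-C\e_n$. Taking $\omega_n=\im E_n$ shows that the other generator has a nonzero eigenvalue $E_n+o(\e_n)$ of the same momentum. Theorem \ref{t:spec} follows from Proposition \ref{p:tasep}. Theorem \ref{t:gap} then follows from Proposition \ref{p:sigma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lyap}]
Couple a process started from an arbitrary $h_0$ with a stationary process $h'$. Apply Lemma \ref{l:mono} to the lowest integer shift of $h_0'$ above $\max h_0$, and to the highest one below $\min h_0$. This gives
\[
\max h_t-\max h_0\le Y_t'/n+\Xi,\qquad\min h_t-\min h_0\ge Y'_t/n-\Xi .
\]
Here $\Xi$ is the sum of $\osc h_0'+\osc h_t'+1$ and two errors controlled by the lemma. Each exponential moment of $\Xi/\sqrt n$ is bounded for large $n$, uniformly in $h_0$ and $\tau$. Iterate over consecutive time intervals of length $t$, using $\osc h\le n$. It follows that $t\lambda_n(\vartheta)$ lies between $\inf_{h_0}\log\Ex e^{\vartheta Y_t'-n|\vartheta|\Xi}$ and $\sup_{h_0}\log\Ex e^{\vartheta Y_t'+n|\vartheta|\Xi}$.

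Put $\Lambda^p_n(s):=n^{3/2}\lambda_n(sn^{-3/2})-Js$. For $a>1$, H\"older's inequality yields
\[
a\log\Ex e^{s\cY/a}-C\le\tau\Lambda_n^p(s)\le a^{-1}\log\Ex e^{as\cY}+C,
\]
with $C$ independent of $\tau$. By Proposition \ref{p:comp}, these logarithms differ by $o(1)$ for $p$ and for TASEP. Hence, for large $n$,
\[
a^2\Lambda_n^\T(s/a^2)-C/\tau\le\Lambda_n^p(s)\le a^{-2}\Lambda_n^\T(a^2s)+C/\tau .
\]
Let $n\to\infty$, then $\tau\to\infty$, then $a\downarrow1$, and use Proposition \ref{p:tasep}. This proves \eqref{e:lyap}, locally uniformly by convexity. By the G\"artner--Ellis theorem, $I_n$ is the Legendre transform of $\lambda_n$. Since $\Lambda$ is superlinear, the rescaled transforms converge.
\end{proof}

\section{Comparison with TASEP}\label{s:comp}
In this section we prove Proposition \ref{p:comp}.

\subsection{Decomposition of the generator}
For $x<y$ at bounded distance, let $T_{x,y}$ exchange $\eta(x)$ and $\eta(y)$ and update $h$ accordingly. Put $A_{x,y}:=(\eta(x)-\eta(y))T_{x,y}$ and
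\[
S_r:=\sum_x(T_{x,x+r}-1),\qquad A_r:=\sum_xA_{x,x+r},\qquad C_r:=A_r-A_{r-1}-A_1 .
\]
Since $\gamma=1$,
\[
L_p=\tfrac12A_1+\sum_{r\ge1}s_rS_r+\sum_{r\ge2}c_rC_r,\qquad s_r=\frac{p(r)+p(-r)}2,\quad c_r=\sum_{r'\ge r}\frac{p(r')-p(-r')}2 .
\]
Let $\mathcal F_\alpha$ be the space of functions with $g(h+1)=\alpha g(h)$. The pairing $\langle f,g\rangle$ makes sense for $g\in\mathcal F_\alpha$ and $f\in\mathcal F_{1/\bar\alpha}$. With respect to it, $S_r$ is symmetric and $A_r$ is antisymmetric. Define
\[
\cE_r(f,g):=-\langle f,S_rg\rangle=\frac12\sum_x\bE\big[\overline{(T_{x,x+r}f-f)}(T_{x,x+r}g-g)\big],\qquad\cC_r(f,g):=-\langle f,C_rg\rangle,
\]
and $\cE_r(f):=\cE_r(f,f)$. For two kernels set
\[
\cB_{p,p'}(f,g):=-\langle f,(L_p-L_{p'})g\rangle=\sum_r(s_r-s_r')\cE_r(f,g)+\sum_r(c_r-c_r')\cC_r(f,g).
\]
Duhamel's formula reads
\begin{equation}\label{e:duh}
\langle f,(P_t^p-P_t^{p'})g\rangle=-\int_0^t\cB_{p,p'}(P_u^{p*}f,P^{p'}_{t-u}g)\,du .
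\end{equation}
Call $F$ \emph{additive} if $F(h+1)-F(h)$ is constant. Write $f\prec F$ if $|f(h')-f(h)|\le F(h')-F(h)$ whenever $h\le h'$.

\begin{lemma}\label{l:form}
The forms $\cE_r,\cC_r$ depend only on increments, and so extend to additive functions. The bounds \eqref{e:sector} hold on $\mathcal F_\alpha$ for $|\alpha|=1$, and the second also holds for additive functions. If $f\prec F$ and $g\prec G$, then $|\cE_r(f,g)|$ and $|\cC_r(f,g)|$ are at most $\cE_r(F,G)$.
\end{lemma}
\begin{proof}
The operator $C_r$ is the sum of $A_{a,c}-A_{a,b}-A_{b,c}$ over the triples $(a,b,c)=(x,x+r-1,x+r)$. Group the height functions into classes by permuting the occupations at $a,b,c$. A nontrivial class is a chain $h_1\le h_2\le h_3$ whose ends are exchanged by $T_{a,c}$. Let $d_1,d_2$ be the increments of $\bar f$ along the chain, and $d_1',d_2'$ those of $g$. Up to the common factor $\binom nm^{-1}$, the class contributes
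\[
\pm(d_1d_2'-d_2d_1')\ \text{ to }\cC_r(f,g),\qquad(d_1+d_2)(d_1'+d_2')\ \text{ to }\cE_r(f,g).
\]
This gives the first and last assertions. Every exchange of bounded range is a product of boundedly many nearest-neighbor exchanges. Conversely, since the support of $p$ generates $\Z$, a nearest-neighbor exchange is a product of boundedly many exchanges of ranges $r$ with $s_r>0$. Now \eqref{e:sector} follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Monotone kernels and diffusion constants}
Call $p$ \emph{monotone} if, for both signs and all $r\ge1$,
\[
p(\pm r)\ge\sum_{r'>r}(r'-r+1)\,p(\pm r').
\]

\begin{lemma}\label{l:order}
If $p$ is monotone, then $f\prec F$ implies $P_t^pf\prec P_t^pF$, and likewise for $P_t^{p*}$.
\end{lemma}
\begin{proof}
It suffices to couple two processes so that the order $h\le h'$ is preserved. Consider a jump of $h$ that raises it on $[x,y)$. If $h<h'$ on this interval, let $h$ jump alone. Otherwise let $i$ and $j-1$ be the first and last points of $[x,y)$ where $h=h'$. Then $\eta'(i)=1$ and $\eta'(j)=0$. Moreover $\eta(i)=0$ if $i>x$, and $\eta(j)=1$ if $j<y$. Let $h'$ jump from $i$ to $j$ at the same moment. This preserves the order.

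If the jump from $i$ to $j$ is available to $h$, it is the only jump assigned to the corresponding jump of $h'$. Otherwise the assigned jumps come from intervals strictly containing $[i,j)$, and their total rate is at most $p(j-i)$. So the assignment is feasible, and $h'$ uses any remaining rate alone. Downward jumps are treated in the same way, with the roles of $h$ and $h'$ exchanged.
\end{proof}

Let $G_p=\cA+U_p$ and $G_p^*=\cA+U_p^*$ solve $L_pG_p=J$ and $L_p^*G_p^*=-J$, where $U_p,U_p^*$ are mean-zero functions of $\eta$. Then $G_p(h_t)-Jt$ is a martingale, so
\[
D_p:=\lim_{t\to\infty}t^{-1}\operatorname{Var}Y_t=2\sum_rs_r\cE_r(G_p)=2\sum_rs_r\cE_r(G_p^*).
\]
For small real $\xi$, the generator $L_p$ has on $\mathcal F_{\exp(in\xi)}$ an eigenvalue $i\xi J-\xi^2D_p/2+O(\xi^3)$. The corresponding eigenvectors of $L_p$ and $L_p^*$ are $1+i\xi G_p+O(\xi^2)$ and $1+i\xi G_p^*+O(\xi^2)$. Evaluate $L_p-L_{p'}$ between a left eigenvector for one kernel and a right eigenvector for the other. At order $\xi^2$ this gives
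\begin{equation}\label{e:D}
D_p-D_{p'}=2\cB_{p,p'}(G_p^*,G_{p'})=2\cB_{p,p'}(G^*_{p'},G_p).
\end{equation}

Suppose $p$ is monotone. Then $G_p=\lim_{u\to\infty}(P^p_u\cA-Ju)$ is increasing, and $G_p(h+1)=G_p(h)+n$. Hence $|G_p(h)-G_p(h')|\le n\|h-h'\|_\infty$. The same holds for $G_p^*$. Therefore
\begin{equation}\label{e:U}
n^{-3/2}U_p\text{ and }n^{-3/2}U_p^*\text{ are $C$-Lipschitz in $\fh$, and have norm at most }C .
\end{equation}

We use two known results. First, consider the ASEP $\frac12A_1+\sigma S_1$ with $\sigma\ge\frac12$, and let $q=\frac{2\sigma-1}{2\sigma+1}$. Its diffusion constant is given by the Derrida--Mallick formula \cite{DM} (see also \cite{PM}):
\begin{equation}\label{e:DM}
D^{\rm ASEP}_\sigma=\frac{2n}{n-1}\sum_{k\ge1}k^2\,\frac{1+q^k}{1-q^k}\,\binom n{m+k}\binom n{m-k}\binom nm^{-2}.
\end{equation}
Thus $D_\T\asymp n^{3/2}$, and $D_\sigma^{\rm ASEP}=D_\T+O(1)$ for fixed $\sigma$. Second, the total variation mixing time of TASEP is $O(n^{3/2})$ \cite{SS}. Hence, for $\psi$ of mean zero,
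\begin{equation}\label{e:SS}
\|(L_\T)^{-1}\psi\|_\infty\le Cn^{3/2}\|\psi\|_\infty .
\end{equation}

Finally, the corrector of TASEP is explicit. The quantity $\min(h-g)$ changes under a jump of $h$, or a reverse jump of $g$, only if $h-g$ has a unique minimizer. In that case exactly one jump of each kind increases it by $1$. With subscripts indicating the variable, we get
\begin{equation}\label{e:dual}
(L_\T)_h\min(h-g)=(L_\T^*)_g\min(h-g).
\end{equation}
Average over $g$, using one fixed lift of each configuration. The right side averages to $J/n$. Hence, up to constants,
\begin{equation}\label{e:GT}
G_\T(h)=n\,\bE_g\min(h-g),\qquad G_\T^*(h)=n\,\bE_g\max(h-g).
\end{equation}

\subsection{Proof of Proposition \ref{p:comp}}
Let $p$ have range $r_0$. Put $S_*:=\sum_{r\le r_0}8^{r_0+1-r}S_r$ and
\[
L_\theta:=(1-\theta)(\tfrac12A_1+S_*)+\theta L_p,\qquad L_{(\sigma)}:=\tfrac12A_1+2S_*+\sigma S_1 .
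\]
The kernel of $L_{(\sigma)}$ is monotone for all $\sigma\ge0$. Choose $\theta_0\in(0,1)$ so small that, for $\theta\in[0,\theta_0]$, the kernel of $L_\theta$ is monotone and Lemma \ref{l:form} gives
\begin{equation}\label{e:cone}
\cB_{(\sigma),\theta}(F,G)\ge0,\qquad|\cB_{\theta,\T}(f,g)|\le C\sum_{r\le r_0}\cE_r(F,G)\le C\,\cB_{\theta,\T}(F,G)
\end{equation}
whenever $f\prec F$ and $g\prec G$. By \eqref{e:sector}, there is a connected complex neighborhood $\Omega$ of $[0,1]$, independent of $n$, on which $\re\langle f,L_\theta f\rangle\le0$ for all $f\in\mathcal F_\alpha$ with $|\alpha|=1$. Therefore
\begin{equation}\label{e:hol}
\theta\mapsto P_t^\theta\text{ is holomorphic on $\Omega$, and }\|P_t^\theta\|\le1\text{ on }\mathcal F_\alpha\text{ for }|\alpha|=1 .
\end{equation}
In Steps 1--3 we fix $\theta\in[0,\theta_0]$ and write $\cB=\cB_{\theta,\T}$.

\textbf{Step 1. Diffusion constants.} By \eqref{e:D} and \eqref{e:cone}, $D_\T\le D_\theta\le D_{(\sigma)}$. The generator $L_{(\sigma)}$ differs from that of ASEP by $2S_*$. So \eqref{e:D} and \eqref{e:sector} give
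\[
|D_{(\sigma)}-D^{\rm ASEP}_\sigma|\le C\sigma^{-1}\big(D_{(\sigma)}D^{\rm ASEP}_\sigma\big)^{1/2},
\]
with $C$ independent of $\sigma$. Letting $n\to\infty$ and then $\sigma\to\infty$, we obtain $D_\theta-D_\T=o(n^{3/2})$ from \eqref{e:DM}.

\textbf{Step 2. Correctors.} We show that $\|U_\theta-U_\T\|=o(n^{3/2})$. For $\psi$ of mean zero define $K\psi(h):=\bE_g[\psi(g)\max(h-g)]$. This is a function of $\eta$, and it equals $\sqrt n\,\bE_g[\psi(g)\max(\fh-\fg)]$ up to a constant. By \eqref{e:dual}, $L_\T^*K\psi-KL_\T\psi$ is constant.

Let $\psi$ be bounded uniformly in $n$, and put $f=K(-L_\T)^{-1}\psi$. By \eqref{e:SS} and \eqref{e:GT}, $f\prec Cn^{1/2}G_\T^*$. Since $-L_\T(U_\theta-U_\T)=(L_\theta-L_\T)G_\theta$,
\[
|\langle K\psi,U_\theta-U_\T\rangle|=|\cB(f,G_\theta)|\le Cn^{1/2}\cB(G_\T^*,G_\theta)=o(n^2),
\]
by \eqref{e:cone}, \eqref{e:D} and Step 1. Let $u$ be a limit of $n^{-3/2}(U_\theta-U_\T)$; it has total mass zero. Letting $\psi$ range over centered bounded continuous functions of the profile shows that $\int\min(\fg-\fh)\,u(d\fh)$ does not depend on $\fg$. By Lemma \ref{l:inj}, $u=0$. By \eqref{e:U} and the Arzel\`a--Ascoli theorem, the convergence to zero holds in norm.

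\textbf{Step 3. Correlations.} We have $P_u^{\theta*}\cA=G_\theta^*-P_u^{\theta*}U_\theta^*-Ju$ and $(L_\theta-L_\T)G_\T=L_\theta(U_\T-U_\theta)$. Hence
\[
\int_0^t\cB(P_u^{\theta*}\cA,G_\T)\,du=\frac t2(D_\theta-D_\T)+\big\langle(P_t^{\theta*}-1)U_\theta^*,\,U_\T-U_\theta\big\rangle=o(n^3).
\]
Fix $\xi\in\R$, $\varphi\in C_0$ and a bounded continuous function $\psi$ on $C_0$. Put
\[
f(h):=\exp\Big(\frac{i\xi\cA(h)}{n^{3/2}}+i\int\varphi\,\fh\Big),\qquad g(h):=\exp\Big(\frac{i\xi\cA(h)}{n^{3/2}}\Big)\,\bE_{\fg}\big[\psi(\fg)e^{i\xi\min(\fh-\fg)}\big].
\]
These lie in the same space $\mathcal F_\alpha$. We have $f\prec Cn^{-3/2}\cA$, and $g\prec Cn^{-3/2}G_\T$ by \eqref{e:GT}. Lemma \ref{l:order} gives $P_u^{\theta*}f\prec Cn^{-3/2}P_u^{\theta*}\cA$ and $P^\T_ug\prec Cn^{-3/2}G_\T$. By \eqref{e:duh} and \eqref{e:cone},
\begin{equation}\label{e:corr}
\langle f,(P_t^\theta-P_t^\T)g\rangle\to0 .
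\end{equation}

\textbf{Step 4. Analytic continuation.} By \eqref{e:hol} and Vitali's theorem, \eqref{e:corr} holds for all $\theta\in\Omega$, in particular for $\theta=1$. Consider subsequential limits in law for $p$ and for TASEP. Letting $\psi$ concentrate at a point $\fg\in C_0$, we find that the pair $(\fh_0,\min(\fh_t+\cY-\fg))$ has the same law in both limits. These laws determine the probabilities of the events $\{\fh_0\in B,\ \fh_t+\cY\ge\ff\}$ for all continuous $\ff$. They therefore determine the law of $(\fh_0,\fh_t,\cY)$.

\textbf{Step 5. Exponential moments.} Let $\vartheta=sn^{-3/2}$ and first take $\theta\le\theta_0$. Apply \eqref{e:duh} to $f=e^{-\vartheta\cA}$ and $g=e^{\vartheta\cA}$. One of these is increasing and the other decreasing. By Lemma \ref{l:order} and \eqref{e:cone}, $\Ex_\theta e^{\vartheta Y_t}\le\Ex_{(\sigma)}e^{\vartheta Y_t}$ for every $\sigma$.

The last expectation is at most $e^{tM}$, where $M$ is the maximum of $\langle f,e^{-\vartheta\cA}L_{(\sigma)}e^{\vartheta\cA}f\rangle$ over real functions $f(\eta)$ of norm $1$. Let $N:=\frac12\sum_x(\eta(x)-\eta(x+1))^2$. The symmetric part of $e^{-\vartheta\cA}A_1e^{\vartheta\cA}$ is $(S_1+2N)\sinh\vartheta$. For $\sigma\ge1$ the quantity being maximized is thus at most
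\[
-\sigma\cE_1(f)+C\sigma n\vartheta^2+\bE[f^2N]\sinh\vartheta .
\]
Put $\Phi:=\sum_x(h(x)-\cA(h)/n)^2$. Direct computation gives $S_1\Phi=2(1-\frac1n)(N-J)$ and $\sum_x(T_{x,x+1}\Phi-\Phi)^2\le8\Phi+2n$. We have $\bE e^{c\Phi/n^2}\le2$. The logarithmic Sobolev inequality $\bE[f^2\log f^2]\le Cn^2\cE_1(f)$ of \cite{LY} then gives $\bE[f^2\Phi]\le Cn^2+Cn^4\cE_1(f)$. Therefore
\[
|\bE[f^2(N-J)]|\le|\cE_1(\Phi,f^2)|\le C\big(\cE_1(f)\,\bE[f^2(\Phi+n)]\big)^{1/2}\le C+Cn^2\cE_1(f).
\]
Choosing $\sigma=C(1+|s|)\sqrt n$ yields $M\le\vartheta J+C(1+|s|)^3n^{-3/2}$. So $\Ex_\theta e^{s\cY}\le C_s$, uniformly in $\theta\le\theta_0$.

Now let $\phi\ge\mathbf 1_{[-1,1]}$ be smooth with compact support. By Fourier inversion and \eqref{e:hol}, the function $\theta\mapsto\Ex_\theta\phi(\cY-a)$ extends holomorphically to $\Omega$, with a bound independent of $a$ and $n$. On $[0,\theta_0]$ it is at most $C_se^{-s|a|}$ for every $s>0$. By the two-constants theorem, its value at $\theta=1$ is at most $C'_se^{-\omega s|a|}$, where $\omega>0$ depends only on $\Omega$ and $\theta_0$. Since $s$ is arbitrary, the proof is complete. \qed

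\section{Asymptotics for TASEP}\label{s:tasep}
In this section we prove Propositions \ref{p:smooth} and \ref{p:tasep}.

\subsection{Bethe functions and their roots}
Identify a height function with the increasing sequence of particle positions $X=(x_i)_{i\in\Z}$ satisfying $x_{i+m}=x_i+n$ and $h(x_i)=\rho x_i-i$. Then $\min h=\min_ih(x_i)$. The shift $h\mapsto h+1$ is the relabeling $x_i\mapsto x_{i+1}$.

Let $\cQ(w):=w^m(1+w)^{n-m}$ and $Z:=z\,\cQ(-\rho)$. By Stirling's formula, $|\cQ(-\rho)|\binom nm\asymp n^{-1/2}$. For a collection $W$ of $m$ roots of $\cQ(w)=Z$, define
\[
\phi_i(x,w):=w^i(1+w)^{x-i},\qquad\psi_W(h):=\det[\phi_i(x_i,w)]_{1\le i\le m,\ w\in W},
\]
\[
E_W:=\sum_{w\in W}w,\qquad\beta_W:=\prod_{w\in W}(1+w),\qquad\alpha_W:=\beta_W\prod_{w\notin W}(-w),\qquad\kappa_W:=\prod_{w\in W}\frac w{1+w}=\frac{(-1)^{m-1}Z}{\alpha_W}.
\]
Let $h^0$ correspond to $(x_1,\dots,x_m)=(1,\dots,m)$. The ratio $\psi_W/\psi_W(h^0)$ extends continuously to coinciding roots, and we use this ratio when roots coincide.

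For $g$ with positions $x_i$, let $g^*$ have positions $-x_{-i}$. Then $\min g^*=-\max g+1-\rho$. Baik and Liu \cite[Proposition 5.1]{BL} proved that the transition probability from $(y_i)$ to $(x_i)$ is
\[
\oint\det\Big[\sum_{w:\,\cQ(w)=Z}\frac{we^{tw}}{n(w+\rho)}\,\frac{\phi_j(y_j,w)}{\phi_i(x_i,w)}\Big]_{i,j=1}^m\frac{dz}{2\pi iz}.
\]
The integral is over any small circle about $0$. By the Cauchy--Binet formula and $\phi_{i+m}(x+n,w)=Z\phi_i(x,w)$, this becomes
\begin{equation}\label{e:BL}
P^\T_t(h,g)=\oint\sum_Wc_We^{tE_W}\psi_W(h)\psi_W(g^*)\frac{dz}{2\pi iz},\qquad c_W:=\pm Z^{-m-1}\prod_{w\in W}\frac w{n(w+\rho)} .
\end{equation}

\begin{lemma}\label{l:bethe}
Let $z\neq0$.
\begin{enumerate}
\item[(a)] The function $\psi_W$ is an eigenfunction of $L_\T$, of $h\mapsto h+1$ and of $X\mapsto X+1$, with eigenvalues $E_W,\alpha_W,\beta_W$. In particular $\beta_W^n=\alpha_W^m$.
\item[(b)] If $h'\le h$, then $\psi_W(h)-\psi_W(h')=\kappa_W\sum_{g\le h,\ g\not\le h'}\psi_W(g)$.
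\end{enumerate}
Conversely, if $E\ne0$ is an eigenvalue of $L_\T$ with momentum $k$, then $(E_W,\alpha_W,\beta_W)=(E,1,e^{2\pi ik/n})$ for some $z\ne0$ and some $W$.
\end{lemma}
\begin{proof}
(a) The forward difference in $x_i$ multiplies the entries of row $i$ by $w$. If $x_{i+1}=x_i+1$, the result is row $i+1$, so blocked jumps contribute zero. This gives $E_W$. The other two eigenvalues follow from the form of $\phi_i$.

(b) Applying the backward difference $\nabla$ to every row multiplies $\psi_W$ by $\kappa_W$. If $x_{i+1}=x_i+1$, then $\nabla\phi_{i+1}(x_{i+1})=\phi_{i+1}(x_{i+1})-\nabla\phi_i(x_i)$. Row operations thus remove $\nabla$ from the rows of particles that are blocked on the left. So
\[
\kappa_W\psi_W(g)=\sum_B(-1)^{|B|}\psi_W(g-\mathbf 1_B),
\]
where $B$ ranges over sets of local maxima of $g$. For a finitely supported function $\psi$, the right side sums over $g\le h$ to $\psi(h)$. Indeed, every $g'\le h$ other than $h$ has a local minimum at which $g'<h$, so its coefficient cancels. Subtracting the same identity for $h'$ leaves a finite sum, which is then valid for every function.

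For the converse, view $W$ as a monic divisor of $\cQ-Z$. The polynomial map $(z,W)\mapsto(E_W,\alpha_W,\beta_W)$ is proper, since $|\beta_W|\to\infty$ as $|z|\to\infty$. Its image is therefore algebraic. Take a polynomial that vanishes on the image, and evaluate it at the three commuting operators in (a). The resulting finite-range operator kills every $\psi_W$. By \eqref{e:BL} at $t=0$, it is zero. So every joint eigenvalue lies in the image. Finally, $z=0$ and $\beta_W\neq0$ force $E_W=0$.
\end{proof}

Define
\[
\sa(w):=\log\frac{1+w}{1-\rho}-\log\frac{-w}\rho,\qquad\sfb(w):=(1-\rho)\log\frac{1+w}{1-\rho}+\rho\log\frac{-w}\rho,
\]
and $\sfc(w):=w+\rho-\chi\sa(w)-(1-2\rho)\sfb(w)$. Then $\sfc'(w)=(w+\rho)^2/(w(1+w))$. In the variable $w=-\rho+\xi\sqrt{\chi/n}$ we have, locally uniformly,
\begin{equation}\label{e:scale}
\frac{\cQ(w)}{\cQ(-\rho)}\to e^{-\xi^2/2},\qquad\sqrt{\chi n}\,\sa\to\xi,\qquad n\sfb\to-\frac{\xi^2}2,\qquad\frac{n^{3/2}}{\sqrt\chi}\sfc\to-\frac{\xi^3}3 .
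\end{equation}
Let $z$ be close to some $z_0\in\mathbb C$. Fix an upward contour $\Gamma$ in the $\xi$-plane that avoids the solutions of $e^{-\xi^2/2}=z_0$ and agrees with $i\R$ outside a compact set. If $|z_0|<1$, take $\Gamma=i\R$. Call a root \emph{excited} if it is in $W$ and to the left of $\Gamma$, or outside $W$ and to the right of $\Gamma$. Put
\[
[W,F]:=\sum_{\text{excited }w\in W}F(w)-\sum_{\text{excited }w\notin W}F(w)-\frac1{2\pi i}\int_\Gamma F\,d\log(1-Z/\cQ).
\]
Suppose $F$ grows at most linearly. By the residue theorem, $[W,F]=\sum_{w\in W}F(w)-mF(0)$ if $F$ is holomorphic to the right of $\Gamma$. If $F$ is holomorphic to the left, then $[W,F]=(n-m)F(-1)-\sum_{w\notin W}F(w)$. Hence
\begin{equation}\label{e:abE}
\alpha_W=e^{[W,\sa]},\qquad\beta_W=e^{[W,\sfb]+\rho[W,\sa]},\qquad E_W=\chi[W,\sa]+(1-2\rho)[W,\sfb]+[W,\sfc].
\end{equation}
For $-1<x<0$ we have
\begin{equation}\label{e:decay}
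|\cQ(x+iy)|\ge|\cQ(x)|(1+y^2)^{n/2}.
\end{equation}
So the limits \eqref{e:scale} can be taken inside the integral over $\Gamma$.

For a root $w$ put $a_w:=\re\sa(w)$ and $\ell_w:=\sqrt n\,|a_w|$. Let $H(a):=\frac12[(1-\rho)^2e^{2\rho a}-\rho^2e^{-2(1-\rho)a}]$. Expressing $|w|$ and $|1+w|$ through $a_w$ and $|z|$ gives
\begin{equation}\label{e:H}
\re w+\tfrac12=|z|^{2/n}H(a_w),\qquad|w+\rho|^2+\chi=|z|^{2/n}H'(a_w).
\end{equation}
On bounded sets $H'(a)-\chi\asymp a^2$.

For $0<|z|\le\frac12$, let $V$ be the set of the $m$ roots to the right of $\re w=-\rho$, and $U$ the set of the other roots. By \eqref{e:H}, $\ell_w\ge c$. By continuity in $z$, $a_v>0>a_u$ for $v\in V$ and $u\in U$. For fixed $|z|=\delta\le\frac12$ the numbers $a_w$ are bounded, and
\begin{equation}\label{e:roots}
c\le\sqrt n\,|w+\rho|\le C\ell_w,\qquad\#\{w:\ell_w\le x\}\le Cx^2 .
\end{equation}
The first bounds come from \eqref{e:scale} and \eqref{e:H}. The last follows from Jensen's formula, since $|\cQ(w)/\cQ(-\rho)|\le e^{Cn|w+\rho|^2}$.

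\subsection{Proof of Proposition \ref{p:smooth}}
Put $N_W:=\sup_h|\psi_W(h)|\,|\alpha_W|^{-\min h}$ and $\ell(W):=\sum_{w\in W\triangle V}\ell_w$.

\begin{lemma}\label{l:unif}
If $\delta$ is small, then for every $K>0$, uniformly on $|z|=\delta$,
\[
\sum_We^{K\ell(W)}\,|c_W|\,N_W^2\,|\alpha_W|^{-\chi t}\,|e^{tE_W}|\le Cn^{-1/2}\binom nm^{-1}.
\]
\end{lemma}
\begin{proof}
\textbf{Step 1. The term $W=V$.} By \eqref{e:abE}, uniformly for $|z|\le\frac12$,
\[
\log|\alpha_V|=O(n^{-1/2}),\qquad\re E_V=\chi\log|\alpha_V|+O(n^{-3/2}).
\]
Given $h$, let $h^\#\ge h$ be the height function with the same minimum whose particles form a single block ending at a minimizer of $h$. If $g\le h^\#$ and $g\not\le h$, then $0\le\min h-\min g\le\osc g$. By Lemma \ref{l:bethe}(b),
\[
|\psi_V(h)-\psi_V(h^\#)|\,|\alpha_V|^{-\min h}\le|\kappa_V|\binom nm\bE_g\big[(1+\osc g)e^{C\osc g/\sqrt n}\big]N_V\le C\delta N_V .
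\]
Since $|\beta_V|=|\alpha_V|^\rho$, the quantity $|\psi_V(h)||\alpha_V|^{-\min h}$ has the same value for all single-block height functions. For small $\delta$, $N_V$ is at most twice this value. We evaluate it at $h^0$ and at $h^{0*}$, whose minima are $-\chi n$ and $1-\rho$.

Both determinants are Vandermonde determinants. For $v\in V$ we have
\[
\prod_{w\ne v}(v-w)=\cQ'(v)=\frac{Zn(v+\rho)}{v(1+v)},\qquad Z=v^m(1+v)^{n-m},
\]
and $|\prod_{u\in U}u|=|\alpha_V|^{1-\rho}$. These identities give
\[
|c_V\psi_V(h^0)\psi_V(h^{0*})|=|\kappa_V|\,|\alpha_V|^{-\chi n}\prod_{u\in U,\,v\in V}\Big|\frac{u(1+v)}{v-u}\Big| .
\]
Apply the residue theorem in both variables. The logarithm of the last product is bounded in absolute value by
\[
\iint\frac{|\log(1-Z/\cQ(w))|\,|\log(1-Z/\cQ(w'))|}{|w-w'|^2}\,|dw|\,|dw'|,
\]
taken over the lines $\re\xi=1$ and $\re\xi'=-1$. This is $O(1)$ by \eqref{e:decay}. Thus $|c_V|N_V^2\le C|\kappa_V|$, which bounds the term $W=V$ as required.

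\textbf{Step 2. A maximum principle.} On $\Z^2$ put $e_w(i,x):=\phi_i(x,w)/\phi_i(x,-\rho)$ and $y:=\rho x-i$. For a root $w$ we have $|e_w|=\delta^{x/n}e^{a_wy}$. Every linear combination $G$ of the $e_w$ satisfies
\begin{equation}\label{e:harm}
G(i,x)=\rho\,G(i+1,x+1)+(1-\rho)\,G(i,x+1).
\end{equation}
Fix $h$ and consider the region $\{(i,x):x\le x_i\}$. It contains $\{y\le\min h\}$ and is contained in $\{y\le\max h\}$. If $G$ is a combination of the $e_v$ with $v\in V$, then $\delta^{-x/n}|G|$ is bounded on the region. By \eqref{e:harm}, at points with $x<x_i$ it is at most $\delta^{1/n}$ times its supremum there. So this supremum equals the supremum over the points $(i,x_i)$.

In particular $\psi_V(h)\ne0$. For $u\in U$ there is thus a unique $G=\sum_{v\in V}R_{vu}e_v$ that agrees with $e_u$ at all the points $(i,x_i)$. It satisfies
\begin{equation}\label{e:max}
|G|\le\delta^{x/n}e^{a_u\min h}\quad\text{on }\{y\le\min h\}.
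\end{equation}

\textbf{Step 3. The coefficients $R_{vu}$.} Let $\Theta(y)$ equal $1$ for $y\le\min h-\sqrt n-2$ and $0$ for $y\ge\min h-2$, with $|\Theta'|\le Cn^{-1/2}$ and $|\Theta''|\le Cn^{-1}$. Fix $v\in V$ and define
\[
\varpi(y):=-v\,\Theta(y+1-\rho)+(1+v)\,\Theta(y-\rho)-\Theta(y),\qquad\mathcal N(G):=\sum_{(i,x)\in\Z^2/\Z(m,n)}\varpi(y)\frac{G(i,x)}{e_v(i,x)} .
\]
By \eqref{e:harm} and summation by parts, $\mathcal N$ does not change when a compactly supported function is added to $\Theta$. It is therefore invariant under shifting $\Theta$ by $1$. On the other hand, this shift multiplies $\mathcal N(e_w)$ by $\big(\frac{w(1+v)}{v(1+w)}\big)^{\pm1}$. Hence $\mathcal N(e_w)=0$ for $w\ne v$. Telescoping gives $\mathcal N(e_v)=v(n-m)+(1+v)m=n(v+\rho)$.

By Taylor expansion and \eqref{e:roots}, $|\varpi|\le C|v+\rho|n^{-1/2}$. The sum has $O(n^{3/2})$ nonzero terms, all covered by \eqref{e:max}. We conclude that
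\[
|R_{vu}|\le Ce^{C\ell_v}e^{(a_u-a_v)\min h}.
\]

\textbf{Step 4. Summation.} Let $W$ arise from $V$ by exchanging $k$ roots. By Cramer's rule, $\psi_W(h)/\psi_V(h)$ is, up to sign, the corresponding $k\times k$ minor of $(R_{vu})$. Also $\log|\alpha_W/\alpha_V|=-\ell(W)/\sqrt n$. Hadamard's inequality therefore gives
\[
N_W\le C^kk^{k/2}e^{C\ell(W)}N_V .
\]
By \eqref{e:roots}, $|c_W/c_V|\le C^ke^{\ell(W)}$. By \eqref{e:H},
\[
t\re(E_W-E_V)-\chi t\log|\alpha_W/\alpha_V|\le\sum_{w\in W\triangle V}(C\ell_w-c\ell_w^3).
\]
The sum in the lemma is thus at most its term $W=V$ multiplied by
\[
\sum_{k\ge0}\frac{k^k}{(k!)^2}\Big(\sum_wCe^{C\ell_w-c\ell_w^3}\Big)^{2k}.
\]
This is bounded, by \eqref{e:roots}.
\end{proof}

\begin{lemma}\label{l:tight}
For TASEP, $n^{-1/2}(\max h_t-\min h_0-\chi t)$ is tight, uniformly over $h_0$.
\end{lemma}
\begin{proof}
Extend the Poisson clocks periodically to $\Z$. They act on all functions with increments in $\{\rho,\rho-1\}$: a ring at $x$ replaces $h(x)$ by $\min\{h(x-1)+\rho,\,h(x+1)+1-\rho\}$. Hence
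\[
h_t(x)=\min_y\{h_0(y)+d(y,x)\}.
\]
Here $d(y,x)$ is the least cost of a path from $(0,y)$ to $(t,x)$ that avoids the rings, paying $\rho$ per right step and $1-\rho$ per left step. By path crossing, $d(y,x')-d(y,x)$ is nonincreasing in $y$ for $x\le x'$. The field $d$ is invariant in law under translations and under $(y,x)\mapsto(-x,-y)$.

Let $h^{\rho'}$ be stationary with $\rho'n$ particles per period and $h_0^{\rho'}(0)=0$. By Proposition \ref{p:comp}, for $u\in\{0,t\}$ and uniformly in $x\in\Z$,
\begin{equation}\label{e:stat}
h_u^{\rho'}(x)=(\rho-\rho')x+\rho'(1-\rho')u+O_{\mathbb P}(\sqrt n).
\end{equation}
The error is tight uniformly for $\rho'$ in a compact subset of $(0,1)$. We have $d(y,x)\ge h_t^{\rho''}(x)-h_0^{\rho''}(y)$ for every $\rho''$. Equality holds for $\rho''=\rho'$ if $y$ is a minimizer for $h_t^{\rho'}(x)$. Taking $\rho''=\rho'\pm\lceil\sqrt n\rceil/n$, we find that all such minimizers satisfy
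\[
x-y=(1-2\rho')t+O_{\mathbb P}(n).
\]

Let $x_1=\lfloor(1-2\rho)t\rfloor$, fix $M$, and put $\rho^\pm=\rho\pm\lceil K\sqrt n\rceil/n$. If $K$ is large, then with high probability the following holds for all $|x-x_1|\le Mn$: the minimizers for $\rho^+$ are positive and those for $\rho^-$ are negative. On this window the increments of $d(0,\cdot)$ then lie between those of $h_t^{\rho^+}$ and $h_t^{\rho^-}$. So $d(0,\cdot)$ has oscillation $O_{\mathbb P}(\sqrt n)$ there. By symmetry, so does $d(\cdot,x_1)$ on $[-Mn,Mn]$.

A minimizer $y$ for $h^\rho_t(x_1)$ is $O_{\mathbb P}(n)$ and satisfies $d(y,x_1)=\chi t+O_{\mathbb P}(\sqrt n)$. Hence $d(0,x)=\chi t+O_{\mathbb P}(\sqrt n)$ uniformly for $|x-x_1|\le n$. Translating a minimizer of $h_0$ to $0$ gives the upper bound on $\max h_t$. The lower bound follows from $d(y,x)\ge h_t^\rho(x)-h_0^\rho(y)$ and \eqref{e:stat}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:smooth}]
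Lift the initial configuration so that $\min h\in[0,1)$. Index the lifts $g$ of the final configuration by the integer $j$ with $j+\min g^*\in[0,1)$. Fix $\e>0$. By Lemma \ref{l:tight}, for large $K$ the part of the transition matrix with $|j-\chi t|>K\sqrt n$ has row sums at most $\e^2$. Its column sums are at most $1$, so its norm is at most $\e$.

For the remaining part use \eqref{e:BL} on $|z|=\delta$. Let $\hat\psi_W(\eta)$ be the value of $\psi_W$ at the lift of $\eta$ with minimum in $[0,1)$, normalized to have supremum norm $1$. Since $|\log|\alpha_W||\le(C+\ell(W))/\sqrt n$, Lemma \ref{l:unif} expresses this part as
\[
\binom nm^{-1}\oint\sum_Wb_W\,\hat\psi_W(\eta)\,\hat\psi_W(\eta'^*)\frac{dz}{2\pi iz},\qquad\sum_We^{\ell(W)}|b_W|\le C .
\]
For large $M$, the terms with $\ell(W)>M$ contribute an operator of norm at most $\e$.

Suppose $\ell(W)\le M$. Take $h,h'$ with minima in $[0,1)$, and compare each with $h\wedge h'$ by Lemma \ref{l:bethe}(b). Each configuration has at most $\|h-h'\|_\infty$ lifts $g$ in the sum, and these satisfy $|\min g|\le1+\osc g$. As in Step 1 of Lemma \ref{l:unif}, we get
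\[
|\hat\psi_W(\eta)-\hat\psi_W(\eta')|\le C_Mn^{-1/2}\|h-h'\|_\infty\le C'_M\|\fh-\fh'\|_\infty .
\]
Altogether $\|P_t^\T f\|\le2\e\|f\|+C_\e|f|_{\rm w}$, which proves the proposition.
\end{proof}

\subsection{Proof of Proposition \ref{p:tasep}}
\textbf{Step 1. Limits of Bethe data.} Suppose $z\to e^\mu$ and the excited roots stay bounded in the $\xi$-plane. The solutions of $e^{-\xi^2/2}=e^\mu$ are the points $\pm\zeta_j(\mu)$. Along a subsequence, $W$ therefore converges to $\{\zeta_j:j\notin H\}\cup\{-\zeta_j:j\in P\}$ for some finite sets $P,H$. Since $[W,1]=0$, we have $|P|=|H|$. By \eqref{e:scale} and \eqref{e:decay},
\begin{equation}\label{e:lim}
\sqrt{\chi n}\,[W,\sa]\to\sS_{P,H}(\mu),\quad n[W,\sfb]\to2\pi i\Big(\sum_{j\in P}j-\sum_{j\in H}j\Big),\quad\frac{n^{3/2}}{\sqrt\chi}[W,\sfc]\to\sE_{P,H}(\mu).
\end{equation}
For $\mu$ in the open strip, the limits are evaluated by taking $\Gamma=i\R$ and integrating by parts. The boundary case follows by continuity.

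\textbf{Step 2. Every point of $\Sigma$ is a limit.} Let $\sS_{P,H}(\mu)=0$. Near $e^\mu$ use the local parameter $z$, or $\sqrt{1-z}$ if $e^\mu=1$. The roots in a bounded $\xi$-window are holomorphic in this parameter, and \eqref{e:lim} holds locally uniformly. The function $\sS_{P,H}$ is not constant, since $P\ne\emptyset$ and so $\re\sS_{P,H}\to-\infty$ as $\re\mu\to-\infty$. By Hurwitz's theorem there are parameters converging to the given one with $[W,\sa]=0$. Then $\alpha_W=1$, so $\psi_W$ is a function of $\eta$ and $\beta_W^n=1$. Now \eqref{e:abE} and \eqref{e:lim} give the required eigenvalue and momentum. The eigenvalue is nonzero by Proposition \ref{p:sigma}.

\textbf{Step 3. There are no other limits.} Let $E\neq0$ be an eigenvalue with $\re E\ge-Cn^{-3/2}$. Take $z$ and $W$ from Lemma \ref{l:bethe}, and let $\psi$ be a multiple of $\psi_W$ of norm $1$. Since $\alpha_W=1$, part (b) of that lemma gives, for all $h,h'$,
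\[
\psi(h)-\psi(h')=\kappa_W\binom nm\bE_g\big[\psi(g)\big(\min(h-g)-\min(h'-g)\big)\big].
\]
Here $|\kappa_W|\binom nm\sqrt n\asymp|z|$. Suppose $|z|\to\infty$ along a subsequence. By Chebyshev's inequality, every neighborhood of a continuous function contains rescaled height functions at which $\psi$ stays bounded. So every limit of $\psi$ satisfies the hypothesis of Lemma \ref{l:inj}, and $|\psi|_{\rm w}\to0$. Since $\|P_t^\T\psi\|=e^{t\re E}\ge c$, this contradicts Proposition \ref{p:smooth}. We may therefore assume that $z\to z_0\in\mathbb C$.

We have $\re[W,\sa]=0$. The integral over $\Gamma$, and the excited roots in any bounded $\xi$-window, contribute $O(n^{-1/2})$ to it. By \eqref{e:H}, an excited root with $|\xi|$ large contributes $-\ell_w/\sqrt n$, with $\ell_w$ large. Hence the excited roots stay bounded.

Suppose $z_0=0$. Then the integral is $o(n^{-1/2})$, while each excited root contributes at most $-cn^{-1/2}$. So $W=V$ and $[V,\sa]=0$. But $\sqrt{\chi n}\,[V,\sa]$ is holomorphic near $z=0$, vanishes there, and converges to $-\Li_{3/2}(z)/\sqrt{2\pi}$. It has no other zero near $0$, which contradicts $z\ne0$.

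Thus $z_0\ne0$ and Step 1 applies. As $[W,\sa]\to0$ and $\alpha_W=1$, we have $[W,\sa]=0$ for large $n$. By \eqref{e:abE} and \eqref{e:lim}, the rescaled eigenvalue and its momentum converge along a subsequence to a point of $\Sigma$.

\textbf{Step 4. Lyapunov exponents.} Start from $W=V$ near $z=0$. Continue analytically along the real axis, both towards $-\infty$ and towards $1$. At $z=1$ two real roots meet at $-\rho$. Continue through this point, which exchanges the two roots, and return along $z\in(0,1)$. Along this arc $E_W$ and $\alpha_W>0$ are real-analytic.

Put $\vartheta=n^{-1}\log\alpha_W$. Then $e^{-\vartheta\cA}\psi_W/\psi_W(h^0)$ is an eigenvector of the matrix $e^{-\vartheta\cA}L_\T e^{\vartheta\cA}$, whose Perron eigenvalue is $\lambda_n(\vartheta)$. Near $z=0$ this eigenvector is positive, so $E_W=\lambda_n(\vartheta)$. Since $\lambda_n$ is real-analytic, the identity holds on the whole arc.

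The two parts of the arc correspond to $P=H=\emptyset$ and $P=H=\{0\}$. The limit $\sS_{P,H}$ runs monotonically through $\R$ along the arc. On the second part this uses $\Li_{1/2}(e^\mu)\le\sqrt{\pi/|\mu|}$. So \eqref{e:abE} and \eqref{e:lim} give \eqref{e:lyap} along a sequence converging to any given $s$. By convexity of $\lambda_n$, it holds locally uniformly. \qed

\appendix
\section{Approximate monotonicity}\label{s:app}
We prove Lemma \ref{l:mono}. Let $D=h'-h$. Call $x$ a \emph{discrepancy} if $\eta(x)\ne\eta'(x)$. Its sign is that of $D(x)-D(x-1)$, and its level is $\max\{D(x-1),D(x)\}$. For small $\beta>0$ put
\[
V_t:=\sum_{\text{discrepancies }x}e^{-\beta\,\mathrm{level}(x)},\qquad B_t:=\sum_xe^{-\beta D_t(x)}\,\mathbf 1\{[x,x+r_0]\text{ contains discrepancies of both signs}\}.
\]
Then $V_0\le n$ and $B_t\le CV_t$. When a clock joining two opposite discrepancies rings, both disappear. Let $K_t$ be the sum of $e^{-\beta D(x)}$ over these annihilations up to time $t$, evaluated at the source site just before the ring.

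Any other ring moves at most one discrepancy. If it does not pass a discrepancy of the opposite sign, the collection of levels is unchanged. Otherwise boundedly many levels change by a bounded amount, and $V$ changes by at most $C\beta e^{-\beta D(x)}$. An annihilation decreases $V$ by at least $ce^{-\beta D(x)}$ if $\beta$ is small. Hence
\begin{equation}\label{e:V}
\Ex V_t+c\,\Ex K_t\le n+C\beta\int_0^t\Ex B_u\,du .
\end{equation}

Consider two opposite discrepancies within distance $r_0$. By the assumption on $p$, a path of allowed jumps of bounded length leads from one of them to the other. Along it, choose two opposite discrepancies with no discrepancy in between. Boundedly many rings on the path annihilate them, in four stages:
\begin{enumerate}
\item move the intermediate particles forward;
\item move the first discrepancy forward through the holes;
\item move the second discrepancy backward through the particles;
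\item ring the clock between the two.
\end{enumerate}
With probability at least $c$, exactly these rings occur in a bounded neighborhood during one unit of time. So $\Ex[K_{u+1}-K_u]\ge c\,\Ex B_u$, and $\int_0^{(t-1)_+}\Ex B_u\,du\le C\,\Ex K_t$.

For small $\beta$, \eqref{e:V} becomes $\Ex V_t+\frac c2\Ex K_t\le n+\frac12\sup_{u\le t}\Ex V_u$. The supremum is finite, so $\Ex[V_t+K_t]\le Cn$. Finally, $e^{-\beta\min D_t}\le C(1+V_t+K_t)$, where the term $K_t$ covers the case in which the last discrepancies have annihilated. \qed

\end{document}
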